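\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\uA}{\underline{A}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}

\title{Lower bounds for spectra of random covers\\ at the Tracy--Widom scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
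\maketitle

\begin{abstract}
Let $X$ be a hyperbolic surface of finite area with at least one cusp. We prove that for every $\ep>0$, with probability tending to $1$, a uniformly random cover of $X$ of degree $n$ has no new Laplacian eigenvalue below $\frac14-n^{-2/3+\ep}$. The exponent $\frac23$ is the one predicted by random matrix theory.
\end{abstract}
{\small\tableofcontents}

\section{Introduction}

Let $X=\Gamma\backslash\mathbb H$ be an orientable hyperbolic surface of finite area with at least one cusp. Its Laplacian $\Delta_X$ has continuous spectrum $[\frac14,\infty)$ and finitely many eigenvalues below $\frac14$. These lift to every finite cover, and the other eigenvalues of the cover are called \emph{new}. We ask how far below $\frac14$ they can lie for the cover $X_n$ defined by a uniformly random homomorphism $\Gamma\to S_n$. We write a.a.s.\ for ``with probability tending to $1$ as $n\to\infty$''.

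Hide and Magee \cite{HM23} proved that a.a.s.\ there is no new eigenvalue below $\frac14-o(1)$. Hide made this effective.

\begin{thm}[{\cite[Theorem 1.2]{Hi23}}]
There is $c=c(X)>0$ such that a.a.s.\ $X_n$ has no new eigenvalue below $\frac14-c\frac{(\log\log\log n)^2}{\log\log n}$.
\end{thm}

The polynomial method of \cite{CGTV24} has since led to better rates. For a \emph{closed} base surface, Hide, Macera and Thomas \cite{HMT25a}, building on \cite{MPvH25}, obtained $\frac14-cn^{-b}$ with an unspecified $b>0$ depending on the genus. They also point out the expected truth. The spectral density of $\mathbb H$ vanishes like a square root at $\frac14$, so the first new eigenvalue should fluctuate on the Tracy--Widom scale $n^{-2/3}$. We reach this scale for every base surface with cusps.

\begin{thm}\label{thm:main}
For every $X$ as above and every $\ep>0$ there is $c>0$ such that, for all large $n$, with probability at least $1-n^{-c}$,
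\[
\spec(\Delta_{X_n})\cap\Big[0,\frac14-n^{-\frac23+\ep}\Big]=\spec(\Delta_X)\cap\Big[0,\frac14-n^{-\frac23+\ep}\Big],
\]
with equal multiplicities.
\end{thm}

This also gives a rate in Buser's conjecture on closed surfaces, proved in \cite{HM23}. Let $X$ be the thrice punctured sphere, which has no eigenvalue in $(0,\frac14)$. By Lemma \ref{lem:loops}, $X_n$ has $n^{o(1)}$ cusps a.a.s., so filling them in as in \cite{BM04} gives a Riemann surface of genus $g\sim n/2$. By the Schwarz lemma its hyperbolic area form is smaller than that of $X_n$, while the Dirichlet energy is conformally invariant. Hence the Poincar\'e inequality of $X_n$ persists, and we obtain closed hyperbolic surfaces with $g\to\infty$ and
\[
\lambda_1\geqslant\tfrac14-g^{-\frac23+o(1)}.
\]

We do not prove a matching upper bound, so the optimality of the exponent $\frac23$ remains a conjecture. We also do not treat closed base surfaces, or the unitary bundles of \cite{Hi23}.

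\subsection{Other related works}

\subsubsection*{Random regular graphs}
Friedman \cite{Fr08} proved that random regular graphs are nearly Ramanujan. Bordenave \cite{Bo20} gave a second proof, and Bordenave and Collins \cite{BC19} treated random lifts. For regular graphs, the rate $n^{-2/3+\ep}$ and the Tracy--Widom law are due to Huang, McKenzie and Yau \cite{HMY24a,HMY24b}, who use Green's functions. Huang and Xu \cite{HX26} prove a local law for random lifts.

\subsubsection*{Other models of random surfaces}
For Weil--Petersson random surfaces, the gap $\frac14-o(1)$ is due to Anantharaman and Monk \cite{AM25}. Polynomial rates with unspecified exponents were found in \cite{HMT25b} and, with cusps, in \cite{HHM26}. Shen and Wu \cite{SW25} proved a nearly optimal gap in the Brooks--Makover model. To our knowledge the exponent $\frac23$ was not known in any model of random hyperbolic surfaces.

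\subsection{A word on the proof}

A new eigenvalue $s(1-s)$ gives a fixed vector of a transfer operator $\cB$, which follows a path once around part of a cusp (Section \ref{sec:setup}). This is the construction of Mayer \cite{Ma91} and Lewis--Zagier \cite{LZ01}, carried out for an arbitrary ideal triangulation. To reach $s-\frac12\approx n^{-1/3}$ we must sum about $n^{1/3}$ terms of the Neumann series of $1-\cB$.

As in \cite{Bo20}, we expand in paths with centered edge variables. We stop each path once it has made a large but bounded number of cycles, or has run many times through a tangle. The unstopped paths form a parametrix, and the stopped ones form its error. Restricted path sums go back to \cite{Fr08}, and self-avoiding ones were used in \cite{Mas14}. Stopping makes the error smaller than any given power of $n$, so a second moment estimate with polynomial losses suffices. For paths of length $K$ each cycle costs $K^3/n$, as in the diagram count of Feldheim and Sodin \cite{FS10}. This is the source of the exponent.

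Paths that wind more than about $n^{1/3}$ steps around a cusp escape this count, and they are not negligible. We add them by two further Neumann series, which need sharp second moments. The functions that are constant along a cusp of $X_n$ are the most delicate, and for them we also use a switching argument.

\subsection{Notation}

Fix $0<\ep<\frac1{100}$ and put
\[
k=n^{\frac13-3\ep},\quad L_1=n^{\frac13-2\ep},\quad K=n^{\frac13-\ep},\quad L_2=n^{\frac23},\quad L_3=kL_2=n^{1-3\ep},\quad \delta=\frac{\log^2n}{k}.
\]
Constants $C,c>0$, and the word ``bounded'', refer to quantities independent of $n$, and $n$ is always large. We write $f\asymp g$ if $cg\leqslant f\leqslant Cg$, and $f\prec g$ if $f\leqslant n^{o(1)}g$. For random $f$, the latter means $\|f\|_{L^q}\leqslant n^{o(1)}g$ for each fixed $q$. An event holds w.h.p.\ if its probability is at least $1-n^{-c}$. Our operators depend on $s\in[\frac12+\delta,1]$, and \emph{their norms include the supremum over these $s$}.

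\section{Set up}\label{sec:setup}

Fix an ideal triangulation of $X$ and let $Y$ be the dual trivalent graph, so that $\Gamma\cong\pi_1(Y)$. A vertex, being a triangle, has three \emph{sides} and three \emph{corners}.

\subsubsection*{Random covers}
Give the edges $e$ of $Y$ independent uniform $n\times n$ permutation matrices $A_e$, transposed when $e$ is reversed. They define a cover $Y_n$ of $Y$, whose vertices carry \emph{labels} in $[n]$, and $Y_n$ is dual to a triangulation of the uniformly random cover $X_n$. For a path $u$ in $Y$, let $A_u$ be the product along $u$, and write $xu=y$ if $A_u(x,y)=1$. With $\mathbf J$ the all-ones matrix, put
\[
\Pi_0=I-\mathbf J/n,\qquad \uA_u=A_u\Pi_0=A_u-\mathbf J/n .
\]
Then $\uA_{uv}=\uA_u\uA_v$. For closed $u$ put $\fix(u)=\Tr A_u$, and write $u\neq1$ if $u$ is not null-homotopic.

Let $\widehat Y$ be the graph with the vertices of $Y_n$ and all $n^2$ possible edges over each edge of $Y$. For an edge $f$ of $\widehat Y$, let $A_f$ be the indicator of $f\in Y_n$. For a graph $G$, $|G|$ is its number of edges.

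\subsubsection*{Words}
A path is \emph{reduced} if its image in $Y$ never backtracks. It then turns left or right at each interior vertex. A \emph{fan} is a reduced path that always turns in one given direction, and so runs through consecutive corners around a cusp. Fix a common period $p\geqslant2$ of all infinite fans in $Y$.

A \emph{state} $\alpha=(e,\pm)$ is an oriented edge of $Y$ with a direction, and $\alpha^*=(e,\mp)$. For $L\geqslant1$, the \emph{syllable} $(\alpha,L)$ is the path $e_1\cdots e_L$ such that $ee_1\cdots e_L$ is a fan of direction $\pm$. Its \emph{pivot} is $e_L$ and its final state is $(e_L,\mp)$. A \emph{word} $w$ is a sequence of $t(w)\geqslant0$ syllables, each starting at the final state of the one before. Every reduced path, regarded as starting after its first edge, is a word. Reversing this path, first edge included, defines the reversed word $\bar w$.

We write $P_\alpha$ for the closed path $(\alpha,p)$ and also for its matrix. If $w$ goes from $\alpha$ to $\beta$ then, after lifting to $\mathbb H$, the path $P_{\alpha^*}$, the syllables of $w$ and the path $P_\beta$ go around pairwise distinct cusps.

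\subsection{The transfer operator}

Given $\alpha=(e,\pm)$, choose the upper half-plane coordinate $\zeta$, reversing orientation if necessary, so that $e$ crosses $\mathrm{Re}\,\zeta=0$ into the triangle $0,1,\infty$ and the syllables from $\alpha$ go around $\infty$. Then $e_L$ crosses a line $\mathrm{Re}\,\zeta=h_L$, where $h_1=1$ and $\lambda_L=h_{L+1}-h_L>0$ has period $p$. The coordinate of the final state of $(\alpha,L)$ is $\lambda_L/(\bar\zeta-h_L)$. In the boundary variable $z=-\zeta$ this is the map
\[
T_{(\alpha,L)}(z)=\frac{\lambda_L}{z+h_L}.
\]
Extend this to words by $T_{uv}=T_vT_u$. Regard $T_w$ as a nonnegative matrix of determinant $\pm1$ with second row $(c_w,d_w)$, and define the \emph{weight} $a(w)=\|T_w\|^{-1}\leqslant1$.

Let $U=\{\mathrm{Re}\,z>-\frac12,\ |z|<r_0\}$, with $r_0$ so large that all $T_{(\alpha,L)}$ map $U$ into one compact subset of $U$. Let $\mathcal K$ be the sum of one copy of the Bergman space of $U$ for each state. For $w$ from $\alpha$ to $\beta$, let $\cL_w$ map the $\beta$-summand to the $\alpha$-summand by
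\[
\cL_wg(z)=(c_wz+d_w)^{-2s}g(T_wz).
\]
Then $\cL_{uv}=\cL_u\cL_v$. The transfer operator on $\mathcal K\otimes\mathbb C^n$ is
\[
\cB=\sum_{\text{syllables }w}\cL_w\otimes\uA_w .
\]

\begin{lem}\label{lem:weights}
We have $a(uv)\asymp a(u)a(v)$, $a(\bar w)\asymp a(w)$, $a(\alpha,L)\asymp1/L$ and $a(w)\leqslant Ce^{-ct(w)}$. For each initial state there is a probability measure $\mu$ on infinite words under which the prefix $w$ has probability $\mu[w]\asymp a(w)^2$.
\end{lem}

\begin{proof}
For nonempty $w$, the first column of $T_w$ is at most the second and the first row is at most $C$ times the second, because this holds for syllables. Hence $|T_w'|\asymp d_w^{-2}\asymp a(w)^2$ on $U$, which gives the first and third claims. The second holds because $2\log\|T_w\|$ is, up to a bounded error, the distance between the centers of the first and last triangles of a lift of $w$. The telescoping identity
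\[
\sum_{L\geqslant1}\frac{|T_{(\alpha,L)}'(z)|}{1+T_{(\alpha,L)}(z)}=\sum_{L\geqslant1}\frac{\lambda_L}{(z+h_L)(z+h_{L+1})}=\frac1{1+z}\qquad(z\geqslant0)
\]
shows that $\mu[w]=|T_w'(0)|/(1+T_w(0))$ defines a probability measure. Given any prefix, the next syllable has length $L$ with probability $\asymp L^{-2}$. So no choice has probability above $1-c$, and $\mu[w]\leqslant e^{-ct(w)}$.
\end{proof}

In particular $\sum a(w)^2\leqslant C$ over the words with a given number of syllables, and also over those with a given number of edges.

\begin{lem}\label{lem:second}
For finitely many nonempty words $w_i$ and random $n\times n$ matrices $N_i$,
\[
\E\Big\|\sum_i\cL_{w_i}\otimes N_i\Big\|^2\leqslant C\log n\sum_{i,j}\big(a(w_i)a(w_j)\big)^{1+\delta}\,\big|\E\Tr N_iN_j^*\big|.
\]
\end{lem}

\begin{proof}
The Bergman kernel is bounded on compact sets. So at each $s$, the operators $\cL_w$ and $\partial_s\cL_w$ have Hilbert--Schmidt norms at most $Ca(w)^{2s}$ and $Ca(w)^{2s}(1+|\log a(w)|)$. Consider the Sobolev space $H^1$ of Hilbert--Schmidt valued functions of $\log(s-\frac12)$. It is a Hilbert space whose norm controls the supremum, and in it $\|\cL_w\|^2\leqslant Ca(w)^{2+2\delta}\log n$. Expand the square in this space.
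\end{proof}

\begin{lem}\label{lem:transfer}
If $s\in(\frac12,1]$ and $s(1-s)$ is a new eigenvalue of $X_n$, then $\cB g=g$ for some $g\neq0$.
\end{lem}

\begin{proof}
Let $\phi$ be an eigenfunction whose sums over the fibers of $X_n\to X$ vanish. At a cusp placed at $\infty$ it is a multiple of $y^{1-s}$, up to an error that decays exponentially with its derivatives. Put $\mathcal P_\zeta(x+iy)=y/((x-\zeta)^2+y^2)$. For a geodesic $\ell$ of the lifted triangulation, with unit normal $\mathbf n$, and a boundary point $\zeta$ behind it, set
\[
I_\ell(\zeta)=\int_\ell\big(\phi\,\partial_{\mathbf n}\mathcal P_\zeta^s-\mathcal P_\zeta^s\,\partial_{\mathbf n}\phi\big).
\]
Under a change of coordinate $\zeta'=\gamma\zeta$ we have $I_\ell(\zeta)=|\gamma'(\zeta)|^sI_\ell(\zeta')$. For the line $x=h$ and $u=h-\zeta$,
\begin{equation}\label{eq:period}
I_\ell=-2su\int_0^\infty\frac{y^s\phi(h+iy)}{(u^2+y^2)^{s+1}}\,dy-\int_0^\infty\frac{y^s\partial_x\phi(h+iy)}{(u^2+y^2)^s}\,dy .
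\end{equation}
This is holomorphic in $\mathrm{Re}\,u>0$. It is $O(u^{1-2s})$ as $u\to\infty$, uniformly for $h=h_L$ by periodicity.

For a state $\alpha$ and a label of the triangle it enters, use the coordinate above and put $g(z)=I_{\{x=1\}}(-z)$. These functions form a vector $g\in\mathcal K\otimes\mathbb C^n$ with $\Pi_0g=g$. Apply Green's formula on the triangle $h_L,h_{L+1},\infty$. The boundary terms at height $y$ in a cusp are $O(y^{-2s})$, so
\[
I_{\{x=h_L\}}=I_{\{x=h_{L+1}\}}+I_{(h_L,h_{L+1})}.
\]
The last term is $\cL_{(\alpha,L)}$ applied to the component of $g$ at the end of the lifted syllable. Summing over $L$ gives $g=\cB g$.

If $g=0$ then, using both normals, \eqref{eq:period} vanishes for all real $u\neq0$. Its odd and even parts then vanish separately. Each integral is an iterated Laplace transform in $u^2$ and $y^2$, so $\phi$ has zero Cauchy data on every $\ell$. Hence $\phi=0$.
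\end{proof}

\section{Random permutations}

\subsection{Strong convergence}

We need one result on strong convergence, and only with a small power saving. Let $\rho_n$ be the random representation of $\Gamma$ on the range of $\Pi_0$, and let $\lambda$ be the regular representation.

\begin{thm}[{Special case of \cite[Theorem 3.9]{CGTV24}}]\label{thm:CGTV}
Let $x\in\mathbb C[\Gamma]$ be a symmetric probability measure on the elements of length at most $q$ in a free basis. For $0<\eta<1-\|\lambda(x)\|$,
\[
\PP\big(\|\rho_n(x)\|\geqslant\|\lambda(x)\|+\eta\big)\leqslant\frac Cn\Big(\frac q\eta\Big)^8\log\frac e\eta,
\]
where $C$ depends only on the rank of $\Gamma$.
\end{thm}

Put $D_\ell(z)=\ell^{-1}(1+z+\dots+z^{\ell-1})$.

\begin{cor}\label{cor:free}
Let $\ell=\lceil n^{1/200}\rceil$, and let $u$ be a word from $\alpha$ to $\beta$ with at most $n^{1/50}$ edges. Then $\E\|D_\ell(P_{\alpha^*})\uA_uD_\ell(P_\beta)\|\leqslant Cn^{-1/400}$.
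\end{cor}

\begin{proof}
The elements $g=P_{\alpha^*}$ and $h=uP_\beta u^{-1}$ fix different cusps, so they freely generate a subgroup of the free group $\Gamma$. On $\ell^2$ of this subgroup, let $E$ project onto the reduced words that begin with $h^{\pm1}$. The $g$-translates of its range are orthogonal, and so are the $h$-translates of its kernel. Thus $\lambda(D_\ell(g))E$ and $(1-E)\lambda(D_\ell(h))$ have norm at most $\ell^{-1/2}$, and $y=D_\ell(g)D_\ell(h)$ satisfies $\|\lambda(y)\|\leqslant2\ell^{-1/2}$. Apply Theorem \ref{thm:CGTV} to $y^*y$ with $\eta=1/\ell$. The exceptional probability is below $n^{-1/2}$.
\end{proof}

\subsection{Exploring fans}

We reveal $Y_n$ one edge at a time, as in \cite{BS87}. Let $H$ be the graph revealed so far. A side is \emph{free} if no edge of $H$ uses it. Enter a vertex through a free side $\sigma$ and keep turning left along $H$ until a free side $\nu(\sigma)$ is reached. The fan so traced, which may have no edges, is a \emph{strand}. The map $\nu$ permutes the free sides, and turning right gives $\nu^{-1}$.

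To explore a fan we follow it along $H$. Whenever it meets a free side $\sigma$, the \emph{source}, we reveal the side $\sigma'$ glued to it, the \emph{target}. The next source is $\nu^{\pm1}(\sigma')$, unless this is $\sigma$ or $\sigma'$. The new $\nu$ is obtained from $\nu\circ(\sigma\ \sigma')$ by deleting $\sigma$ and $\sigma'$ from their cycles. So its number of fixed points can increase only if $\sigma'=\nu^{\pm2}(\sigma)$, and then by at most two.

Given a set $B$ of free sides, call a step an \emph{incident} if one of $\sigma',\nu^{\pm1}(\sigma')$ lies in $B$, or $\nu(\sigma')=\sigma'$, or $\sigma'=\nu^i(\sigma)$ with $|i|\leqslant2$. Let $\nu_0$ be the initial number of fixed points of $\nu$.

\begin{lem}\label{lem:incidents}
Condition on $H$ and explore fans of total length at most $L$, where $|H|+L\leqslant n/2$. The probability of at least $r$ incidents is at most $e^{|B|+\nu_0}(CL/n)^r$. If there are $r$ incidents then, apart from the first source of each fan, at most $2r$ sides of $B$ get used.
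\end{lem}

\begin{proof}
Before the $r$-th incident, each step is an incident with conditional probability at most $C(|B|+\nu_0+r)/n$. Sum over the at most $(eL/r)^r$ choices of times. For the last claim, any other side of $B$ that gets used is the target of an incident or the source following one.
\end{proof}

\begin{lem}\label{lem:fresh}
Condition on $H$ with $|H|\leqslant L$ and $\nu_0$ bounded, and fix a corner $\kappa$. Explore a reduced path of length at most $L$, made of $t$ fans, that leaves a given vertex through a free side. With probability at least $1-CtL\log n/n$:
\begin{enumerate}
\item there is no incident for $B=\emptyset$;
\item each fan ends at a new vertex, that is, one not on $H$, not containing $\kappa$, and not visited before;
\item the last fan never arrives at $\kappa$ or returns to its first corner.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $L\leqslant n/4$, and then (1) follows from Lemma \ref{lem:incidents}. Assume (1), and consider a fan with $\ell$ edges that leaves through a free side. Let edge number $\ell-i$ be the last one it reveals. If the fan does not end at a new vertex, the target of that step lies on an old vertex and begins a strand with at least $i$ edges. There are at most $CL/(1+i)$ such sides. Summing over $i$ and over the fans gives (2).

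For (3), treat the first edge of the last fan as a fan of its own, so that it ends at a new vertex. To reach either corner afterwards, the fan must enter the strand of that corner through its initial free side. This side is not the current source, since the strand entered there consists of one corner of the new vertex. Apply Lemma \ref{lem:incidents} with $|B|\leqslant2$.
\end{proof}

\begin{lem}\label{lem:loops}
Let $P=P_\alpha$. The number of labels on cycles of $P$ of length at most $L$ is $\prec L$, and so $P$ has $\prec1$ cycles. If $u$ is a closed path with the same base point, made of at most $\log^3n$ fans of length at most $L$, then
\[
\sum_{|j|\leqslant L,\ uP^j\neq1}\fix(uP^j)\prec L .
\]
\end{lem}

\begin{proof}
After reduction, each $uP^j$ is a fixed path $u_0$ followed by an initial segment of one of two fans. Fix one of these fans, and let $\mathcal F$ be the set of labels fixed by one of the corresponding $uP^j\ne1$. For $x\in\mathcal F$, the conclusion of Lemma \ref{lem:fresh} fails for $u_0$ followed by that fan, where $\kappa$ is the corner of $P$ at $x$.

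Explore from $q$ independent uniform labels in turn, abandoning each exploration at its first incident. Then $\nu_0\leqslant2q$ throughout. Each time, the conditional probability of starting on $H$ or of such a failure is $\prec L/n$. Hence $\E|\mathcal F|^q\prec L^q$. Taking $u$ trivial gives the first claim. Finally, a label on a $P$-cycle of length $\ell$ is fixed by $uP^j$ for at most $1+2L/\ell$ values of $j$, and the sum of $1/\ell$ over all labels is the number of cycles.
\end{proof}

Call a word \emph{simple of order $t_0$} if it is a concatenation of at most $t_0$ blocks of the following two kinds: a syllable of length at most $n$, or a power $u^j$ where $j\leqslant\log^2n$, $t(u)\leqslant t_0$, and all syllables of $u$ have length at most $n^{1/100}$. The order will always be bounded. Subwords are simple of order $t_0+2$, and Lemma \ref{lem:weights} gives
\begin{equation}\label{eq:l1}
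\sum_{w\text{ simple}}a(w)\prec1 .
\end{equation}

\begin{cor}\label{cor:loops}
Consider closed paths $u$ made of boundedly many simple words $u_i$, each possibly run backwards or with its last edge omitted. Then $\sum_{u\neq1}\fix(u)\prod_ia(u_i)\prec1$.
\end{cor}

\begin{proof}
Single out a longest syllable, with length in a dyadic range $(L/2,L]$. Its weight is at most $C/L$. Fix its length modulo $p$ and the rest of the path. By \eqref{eq:l1} these choices have total weight $\prec1$. The remaining paths are conjugate to a family $u'P^j$, and Lemma \ref{lem:loops} applies.
\end{proof}

\subsection{Cancellation}

An edge of a graph $G\subset\widehat Y$ is a \emph{turning edge} if its endpoints have degree two and, with its two neighbors, it forms a reduced path that turns once in each direction. The next lemma adapts Bordenave's bound for centered products \cite{Bo20} to the presence of long fans.

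\begin{lem}\label{lem:cancel}
Let $G\subset\widehat Y$ have $O(K)$ edges and cycle rank $\chi$. Let $S$ be a set of turning edges, and let $H\subset G\setminus S$. Let $|\Phi|\leqslant1$ be determined by exploring a bounded number $F$ of given fans of length at most $pL_3$. Then
\[
\Big|\E\Big[\Phi\prod_{f\in H}A_f\prod_{f\in S}\big(A_f-\tfrac1n\big)\Big]\Big|\leqslant C^{\chi+1}n^{F}\,n^{-|H|-|S|}\,n^{-\ep|S|/4}.
\]
The same bound holds for the probability that $H\cup S\subset Y_n$ and the fans cross every edge of $S$.
\end{lem}

\begin{proof}
Put $\theta=n^{-3\ep}$. Since $K^2=o(n)$, any $j$ edges of $G$ are present with probability at most $2n^{-j}$. Condition on $H\subset Y_n$ and explore the fans. This splits $S$ into the set $S_1$ of edges that were crossed, the set $S_2$ of other edges with a side that was used, and the rest $S_0$.

Suppose that $j$ edges of $S_0$ lie over an edge of $Y$ with $n'$ unrevealed lifts. Any $i$ of them are present with conditional probability $(n'-i)!/n'!=\E\,\xi^{-i}$, where $\xi$ is a Gamma variable of shape $n'+1$. So their centered product has conditional expectation $\E(1/\xi-1/n)^j$. Now $\|\xi-n\|_{L^{2j}}\leqslant C(L_3+\sqrt{jn})\leqslant C\theta n$ and $\|1/\xi\|_{L^{2j}}\leqslant2/n$. Thus $S_0$ contributes at most $(C\theta/n)^{|S_0|}$, while $S_2$ contributes $n^{-|S_2|}$.

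To bound the probability of given $S_1,S_2$, condition instead on $H\cup S_1\subset Y_n$. Then $\nu_0\leqslant2\chi$, because the fixed points of $\nu$ lie on distinct boundary curves of those components of this ribbon graph that contain cycles. Let $B$ consist of the sides of $S_2$ and the ends of the strands through $S_1$, so $|B|\leqslant4|S|$. A turning edge is first or last in any fan of $G$ containing it, so a strand contains at most two edges of $S_1$. A fan reaches a strand only by starting in it or through one of its ends, and a side ends at most two strands. With $r$ incidents, Lemma \ref{lem:incidents} therefore gives $|S_1|+|S_2|\leqslant2F+5(2r+F)$. So the conditional probability is at most
\[
e^{4|S|+2\chi}(C\theta)^{(|S_1|+|S_2|)/10-F}.
\]
Summing over the $3^{|S|}$ splittings proves the first claim. The case $S_1=S$ is the second.
\end{proof}

\section{Construction of the parametrix}

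Write $\cB=\cB_1+\cB_2+\cB_3$, according to whether the length of the syllable lies in $[1,L_1]$, $(L_1,L_2]$ or $(L_2,\infty)$.

\subsection{Long syllables}

On the unit circle define
\[
\Psi_L=\frac1L\sum_{1\leqslant2^i\leqslant L}2^i|D_{2^i}|^2=\sum_{|j|<L}\psi_jz^j .
\]
Then $0\leqslant\psi_j\prec1/L$ for $L\leqslant n$, and $\Psi_L(e^{i\theta})\asymp\min(1,1/(L|\theta|))$ for $|\theta|\leqslant\pi$. For $i=1,3$, let $\sU_i$ and $\sV_i$ act on the $\alpha$-summand of $\mathcal K\otimes\mathbb C^n$ by $\Psi_{L_i}(P_\alpha)^{1/2}$ and $\Psi_{L_i}(P_{\alpha^*})^{1/2}$. They are invertible and commute with $\Pi_0$.

\begin{lem}\label{lem:factor}
We have $\cB_2=\sU_1\widehat\cB_2\sV_1$ and $\cB_3=\sU_3\widehat\cB_3\sV_3$, where $\|\widehat\cB_2\|\leqslant C\log n$ and $\|\widehat\cB_3\|\leqslant Ck$.
\end{lem}

\begin{proof}
Fix $\alpha$ and $1\leqslant r\leqslant p$, and let $\beta$ be the final state of $(\alpha,r)$. The syllables $(\alpha,jp+r)$ with length in a subinterval of $(L,\infty)$ contribute
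\[
\mathsf b(P_\alpha)\uA_{(\alpha,r)}=\uA_{(\alpha,r)}\mathsf b(P_{\beta^*}),\qquad \mathsf b(z)=\sum_j\cL_{(\alpha,jp+r)}z^j .
\]
Differentiating in $h_\ell$ shows that $\|\cL_{(\alpha,\ell+p)}-\cL_{(\alpha,\ell)}\|\leqslant C\ell^{-2}$. Summation by parts then gives
\begin{equation}\label{eq:symbol}
\|\mathsf b(e^{i\theta})\|\leqslant C/(L|\theta|).
\end{equation}
Also $\|\mathsf b\|\leqslant C\sum\ell^{-1-2\delta}$, which is at most $C\log n$ for $\cB_2$ and $Ck$ for $\cB_3$. Hence $\|\mathsf b\|\leqslant C\Psi_{L_1}\log n$ in the first case and $\|\mathsf b\|\leqslant Ck\Psi_{L_3}$ in the second.
\end{proof}

\subsection{Short syllables}

A \emph{labelled word} $\gamma$ is a lift to $\widehat Y$ of a word whose syllables have length at most $L_1$. Its value $\val(\gamma)$ is the product over its steps $f$ of $A_f-\frac1n$ at pivots and $A_f$ elsewhere. We keep only those $\gamma$ in which distinct non-pivot edges share no side, since the others have value zero. For nonempty $w$, the entry $\uA_w(x,y)$ is the sum of $\val(\gamma)$ over the lifts from $x$ to $y$.

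Let $R$ and $Q$ be large constants. An edge is \emph{heavy} if at least $Q$ of the syllables of $\gamma$ cross it. We call $\gamma$ \emph{tame} if
\begin{itemize}
\item[(T1)] it has at most $k$ syllables;
\item[(T2)] the graph it traces has at most $K$ edges;
\item[(T3)] this graph has cycle rank at most $R$;
\item[(T4)] each component of the graph of heavy edges has at most one cycle.
\end{itemize}
Prefixes of tame words are tame. We call $\gamma$ \emph{critical} if it is not tame but becomes tame when its last syllable is removed. With $E_\gamma$ the matrix unit given by the first and last labels of $\gamma$, put
\[
\cR=\sum_{\gamma\text{ tame}}\val(\gamma)\,\cL_\gamma\otimes E_\gamma,\qquad
\cE=\sum_{\gamma\text{ critical}}\val(\gamma)\,\cL_\gamma\otimes E_\gamma .
\]
The empty words contribute the identity to $\cR$, and therefore
\begin{equation}\label{eq:parametrix}
\cR(1-\cB_1)=1-\cE .
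\end{equation}
We write $\cR_\cW$ and $\cE_\cW$ for the sums restricted to lifts of words in a set $\cW$.

In the graph traced by one or several labelled words, the \emph{nodes} are their endpoints and the vertices of degree other than two. The nodes cut the graph into \emph{branches}.

\begin{lem}\label{lem:trim}
Every tame or critical $\gamma$ can be shortened to a labelled word $\gamma^\circ$ that visits each vertex a bounded number of times. This is done by replacing, at boundedly many places, a power $\omega^j$ of a closed subpath, with $j>Q+2$, by $\omega^{Q+2}$. The sum of $a(\gamma)$ over all $\gamma$ with a given $\gamma^\circ$ is $\prec a(\gamma^\circ)$.
\end{lem}

\begin{proof}
Set aside the last syllable. By (T3), the rest traces a graph with boundedly many branches. In each branch choose a non-heavy edge if there is one, and set aside the boundedly many syllables crossing these edges. By (T4), each remaining stretch is a reduced path in a graph with at most one cycle. So it has the form $u\omega^ju'$, where $u,\omega,u'$ visit each vertex at most twice. A syllable that was set aside, without its pivot, is a fan in a graph using no side twice. So it has the form $\omega^ju$, where $\omega$ and $u$ pass each corner at most once. Shortening these powers gives $\gamma^\circ$.

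Given $\gamma^\circ$ there are boundedly many choices for the places, since outside the last syllable each $\omega$ passes through a node. If $\omega^2$ is a fan, restoring $j$ copies lengthens one syllable, whose length in $\gamma^\circ$ is $O(|\omega|)$. This multiplies the weight by $O(1/j)$, and $j\leqslant n$. Otherwise it inserts the $j$-th power of a nonempty word $u$, and multiplies the weight by $O(a(u^j))=O(e^{-cj})$.
\end{proof}

Shortening does not change the graph, the heavy edges, or which branches are traversed only once.

\section{Probabilistic bounds on operator norms}

\subsection{Preliminaries}

Let $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_m)$ be a tuple of tame or critical labelled words, with $m$ bounded. Let $G$ be the graph they trace, $\chi$ its cycle rank and $b$ its number of branches. Counting degrees gives $b\leqslant3\chi+6m$. From now on we count as turning edges only those not incident to a node. They are pivots whenever they are crossed. The \emph{core} of a branch is the word running from its first turning edge to its last, if it has any. Let $S$ be the set of turning edges on the branches that are traversed exactly once in total. Put
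\[
\mathsf w(\boldsymbol\gamma)=n^{-|G|+\ep\chi-\ep|S|/8}\prod_ia(\gamma_i).
\]

\begin{lem}\label{lem:count}
If $\Phi$ is as in Lemma \ref{lem:cancel}, with $F\leqslant m$, then
\begin{equation}\label{eq:one}
\Big|\E\Big[\Phi\prod_i\val(\gamma_i)\Big]\Big|\prod_ia(\gamma_i)\leqslant n^{2m-\ep(\chi+|S|)/8}\,\mathsf w(\boldsymbol\gamma).
\end{equation}
Moreover $\sum_{\boldsymbol\gamma}\mathsf w(\boldsymbol\gamma)\leqslant n^{4m}$. The constants $R,Q$ affect only how large $n$ must be.
\end{lem}

\begin{proof}
The total factor of an edge $f\notin S$ is $\eta_1A_f+\eta_0$, where $|\eta_1|\leqslant1$ and $|\eta_0|\leqslant1/n$. In fact $|\eta_0|\leqslant n^{-2}$ unless $f$ is crossed exactly once, as a pivot. Such an edge is incident to a node, so there are at most $2b$ of them. Expanding and applying Lemma \ref{lem:cancel} gives \eqref{eq:one}.

For the sum, Lemma \ref{lem:trim} lets us replace each $\gamma_i$ by $\gamma_i^\circ$. Fix $\chi$ and $b$. We first choose the abstract graph of nodes and branches, together with the $m$ walks on it. The walks take $O(b)$ steps and the degrees are bounded. At each step we name a known branch at the current node or declare a new one, and for a new one we name its other end. So there are at most $C^{b+1}b^b$ choices. The lengths of the branches can be chosen in at most $(CK/b)^b$ ways, and the labels in at most $n^{|G|+m-\chi}$ ways.

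It remains to choose the path in $Y$ under each branch. A branch without turning edges is a fan and has boundedly many choices. Any other branch consists of a fan with $q_1$ edges, the core $w$, and a fan with $q_2$ edges. Cut the words at the ends of the cores, at a cost $C^{b+1}$. A syllable adjacent to a core has length at least half the corresponding $q_i$, and a syllable has only two ends. So each traversal of the branch can be assigned the factor $Ca(w)(q_1q_2)^{-1/2}$.

If a branch of given length is traversed at least twice, its choices thus contribute at most
\[
C\sum_{q_1,q_2}\frac1{q_1q_2}\sum_wa(w)^2\leqslant C\log^2n ,
\]
as the number of edges of $w$ is determined by $q_1,q_2$. If it is traversed once, it carries a further factor $n^{-\ep t(w)/8}$. The words with $t$ syllables have total weight at most $(C\log n)^{t+1}$, and $\sum(q_1q_2)^{-1/2}\leqslant C$ when $q_1+q_2$ is given. So the same bound holds. Altogether,
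\[
\sum_{\boldsymbol\gamma}\mathsf w(\boldsymbol\gamma)\prec n^m\sum_{\chi\geqslant0}n^{-(1-\ep)\chi}(CK\log^2n)^{3\chi+6m}\prec n^{3m},
\]
because $K^3=n^{1-3\ep}$.
\end{proof}

With Lemma \ref{lem:second}, the case $m=2$ shows that for any given $\cW$,
\begin{equation}\label{eq:crude}
\|\cR_\cW\|\leqslant n^7\quad\text{w.h.p.}
\end{equation}

\subsection{The error term}

\begin{prop}\label{prop:error}
For every $N$ there are $R,Q$ and an event $\mathcal G$, holding w.h.p., such that $\E\,1_{\mathcal G}\|\cE_\cW\|^2\leqslant n^{-N}$ for every set of words $\cW$.
\end{prop}

\begin{proof}
A \emph{tangle} is a connected subgraph of $\widehat Y$ with cycle rank two and no leaves. It consists of at most three paths between its vertices of degree at least three. Call it \emph{forbidden} if it uses some side twice, or if each of these paths, read as a word, has weight at least $n^{-1/10}$. By Lemma \ref{lem:weights} there are $\prec n^{1/5}$ such words, each with $\prec n^{1/10}$ edges. Each triple of words gives a tangle in $Y_n$ with probability $O(1/n)$. So the event $\mathcal G$ that $Y_n$ contains no forbidden tangle holds w.h.p.

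If the heavy edges of $\gamma$ contain a forbidden tangle, with edges $f_1,f_2,\dots$, multiply $\val(\gamma)$ by
\[
1-\prod_iA_{f_i}=\sum_i(1-A_{f_i})\prod_{j<i}A_{f_j}.
\]
This changes nothing on $\mathcal G$. Now drop $1_{\mathcal G}$ and apply Lemma \ref{lem:second}. In the $i$-th term the edge $f_i$ has $|\eta_0|,|\eta_1|\leqslant n^{-Q}$. So \eqref{eq:one} gains a factor $n^{2-Q}$ for every pair containing a modified word. These pairs are negligible when $Q$ is large.

Take $R=8(N+13)/\ep$. By Lemma \ref{lem:count}, the pairs with $\chi>R$ or $|S|>R$ contribute $\prec n^{-N-1}$. This covers failures of (T3). For the other pairs, $b\leqslant3R+12$. If (T1) fails, then $a(\gamma)^\delta\leqslant Ce^{-c\log^2n}$, which suffices.

If (T2) fails, some core has at least $cK$ edges. Its branch is traversed at least twice, as $|S|\leqslant R$. Let $\ell_i$ be the syllable lengths under $\mu$. Since the conditional probability of $\ell_i=\ell$ is $O(\ell^{-2})$,
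\[
\int\exp\Big(\sum_{i\leqslant k+1}\min(\ell_i/L_1,1)\Big)\,d\mu\leqslant\Big(1+\frac{C\log n}{L_1}\Big)^{k+1}\leqslant C .
\]
So for this core the sum $\sum a(w)^2$ in the proof of Lemma \ref{lem:count} is at most $Ce^{-cn^\ep}$.

Finally, suppose (T4) fails and $\gamma$ was not modified. Then the heavy edges contain a reduced path of weight below $n^{-1/10}$, made of at most $b$ branches. So one of these branches has a core of weight at most $n^{-c}$, or has a fan with at least $n^c$ edges outside its core. Here $c$ depends on $R$ but not on $Q$. In the first case the core is traversed at least $Q$ times, while the count used only two traversals. In the second case at least $Q$ syllables outside the cores have weight $O(n^{-c})$. We use these weights in place of the factors $(q_1q_2)^{-1/2}$, at a cost of at most $n^{2b}$. In both cases we gain $O(n^{2b-c(Q-2)})$, which suffices for large $Q$.
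\end{proof}

\subsection{Words that are not simple}

Given $t_0$, write $\cR=\cR_{\rm s}+\cR_{\rm ns}$, where $\cR_{\rm s}$ collects the words that are simple of order $t_0$. A \emph{monomial} of degree $M$ is a product $\cR_*\cB_2\cR_*\cdots\cB_2\cR_*$ with $M$ factors $\cR_*\in\{\cR_{\rm s},\cR_{\rm ns}\}$.

\begin{prop}\label{prop:fine}
There is $j_0=j_0(\ep)$ with the following property. Let $t_0$ be large in terms of $M,R,Q$. Let $\mathcal M$ be a monomial of degree at most $M$ with $j$ factors $\cR_{\rm ns}$.
\begin{itemize}
\item[(a)] If $j\geqslant1$, then $\E\|\sV_3\mathcal M\sU_3\|^2\prec n^{-\ep}k^{-2}$.
\item[(b)] If $j\geqslant j_0$, then $\E\|\sV_1\mathcal M\sU_1\|^2\prec n^{-\ep}$.
\end{itemize}
\end{prop}

\begin{proof}
Put $L=L_3$ in (a) and $L=L_1$ in (b).

\emph{Step 1: reduction to bounded complexity.} Fix the initial and final states $\alpha,\beta$ and apply Lemma \ref{lem:second}. Each term is a closed walk with two halves, one from $\mathcal M$ and one from its adjoint. A half consists of tame labelled words joined by syllables of $\cB_2$, which we call \emph{links}. The halves are joined by two \emph{caps} $P_{\alpha^*}^i$ and $P_\beta^{i'}$, where $|i|,|i'|<L$, with weights $\psi_i,\psi_{i'}\prec1/L$. Links and caps carry labels only at their ends. The product $\Phi$ of their matrix entries is determined by $m\leqslant2M$ fans, where $m$ is the number of labelled words. The total weight of all choices of links and caps is $\prec1$.

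Put $t_1=\lceil200M/\ep\rceil$. By Lemma \ref{lem:count} we may discard the terms with $\chi>t_1$ or $|S|>t_1$, at a cost $O(n^{-2})$. The remaining graphs have boundedly many branches. Call a branch \emph{long} if it has more than $t_1$ turning edges. A long branch is traversed at least twice.

Suppose a word $\gamma$ from $\cR_{\rm ns}$ traverses no long branch. Then the number of syllables of $\gamma^\circ$ is bounded independently of $t_0$. Since $\gamma$ is not simple, one of the powers $u^i$ restored in Lemma \ref{lem:trim} has $i>\log^2n$, or has $i\geqslant ct_0$ and a syllable longer than $n^{1/100}$. This gains a factor $n^{-ct_0}$ in Lemma \ref{lem:count}. For large $t_0$ we discard these terms too. In the remaining terms we take absolute values inside the expectation and replace each $\gamma$ by $\gamma^\circ$, which costs $n^{o(1)}$.

\emph{Step 2: bands and clusters.} Call the cores of the long branches, with their first and last turning edges, \emph{bands}. The \emph{multiplicity} of a band is its number of traversals. Removing these traversals cuts the closed walk into boundedly many \emph{pieces}, each with boundedly many syllables, links and caps. Form the graph whose vertices are the ends of bands and whose edges are the pieces. Its components are \emph{clusters}. The degree of a vertex is the multiplicity of its band.

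Suppose a cluster has two vertices, and all its pieces are one and the same labelled path between them, without links or caps. The two vertices belong to different bands, since otherwise the walk would contain no cap. Join these bands along that path into a single band, and repeat for as long as possible. Every band then has at most $k$ syllables and begins with the core of a long branch.

\emph{Step 3: summing over the bands.} Consider the first $t_1$ turning edges of a band. By the second claim of Lemma \ref{lem:cancel} and by Lemma \ref{lem:count}, the event that the links and caps cross all of them contributes $\prec n^{6m+\ep t_1/8-\ep t_1/4}\leqslant n^{-3}$. Outside these events, choose such an edge $f$, not crossed by them, in each band. Its factor is at most $A_f+n^{-2}$. Every other edge has a factor $\eta_1A_{f'}+\eta_0$ with $\eta_0,\eta_1\geqslant0$. Expand these factors, and condition on the edges required to be present and on those revealed by the links and caps. This shows that the factor of each chosen $f$ may be replaced by $3/n$.

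Now drop all constraints of distinctness, and sum over the interior labels of each band from its two ends towards $f$. This costs $(1+1/n)^{k+1}\leqslant2$. By Lemma \ref{lem:weights}, the sum over the word of the band gives $Ck$ if the multiplicity is two, and $C$ if it is larger.

Put $\tau=(k/n)^{1/2}=n^{-1/3-3\ep/2}$. It remains to bound, for each of boundedly many combinatorial types, the expectation of the product over the clusters of
\[
V=W\,\tau^{d_2}\,n^{-d_3/2}\leqslant W\tau^d .
\]
Here the cluster has $d_2$ vertices of degree two and $d_3$ of higher degree, and $d=d_2+d_3$. The variable $W$ is the weighted sum over the paths and labels of its pieces, with each centered factor $A-\frac1n$ replaced by $A+\frac1n$, and without the terms that Step 2 would have joined. By H\"older's inequality we may bound the clusters separately in the sense of $\prec$.

\emph{Step 4: bounds for one cluster.} We claim:
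\begin{itemize}
\item[(i)] always $W\prec n$;
\item[(ii)] $W\prec1$ if some piece is a loop without a cap;
\item[(iii)] $W\prec n/L_1$ if a cycle of pieces contains a link, and $W\prec n/L$ if one contains a cap;
\item[(iv)] $W\prec n/L_1$ if $d\leqslant2$.
\end{itemize}
For given paths, each piece is a nonnegative matrix with bounded row and column sums, and the paths have total weight $\prec1$. Summing labels along a spanning tree gives (i). In the same way, $W$ is at most $n^{o(1)}$ times the weighted sum of the traces around any chosen cycle of pieces. Expand such a trace. A term containing $\mathbf J/n$ equals $1$. The other term is $\fix(u)$ for a closed path $u$, and by Corollary \ref{cor:loops} the paths $u\neq1$ contribute $\prec1$.

In (ii), $u$ is reduced and nonempty, so $u\neq1$. In (iii), the equation $u=1$ determines the length of the link or cap from the rest, and its weight is $\prec1/L_1$ or $\prec1/L$. In (iv), by (ii) and (iii) we may assume that $d=2$ and that all pieces join the two vertices and have no links or caps. Two of them then differ as labelled paths, and we use the cycle they form. If $u=1$ they lie over the same path of $Y$, so they cannot both lie in $Y_n$. Thus the term $\fix(u)$ with $u=1$ is absent, and the claim is proved.

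Call a cluster \emph{exceptional} if $d=1$ and all its pieces contain caps. By (i), (ii) and (iv),
\begin{equation}\label{eq:cluster}
W\tau^d\prec n^{-\ep d/2}\ \text{ if it is not exceptional},\qquad V\prec n^{1/3+\ep/2}\ \text{ if it is.}
\end{equation}

\emph{Step 5: proof of (a).} Each half traverses a band, so the caps lie in different pieces. A cluster containing a cap satisfies
\[
V\prec n^{3\ep}\tau^{\min(d,2)} .
\]
Indeed, if the cap lies on a cycle of pieces, this is (iii). Otherwise its piece is a bridge, and each side of the bridge has a vertex of odd degree, so $d_3\geqslant2$. If $d\geqslant4$, then (i) gives $V\prec\tau^2$. If $d\leqslant3$, one side is a single vertex with a loop, and (ii) or (iii) applies.

By \eqref{eq:cluster}, the product is therefore $\prec n^{6\ep}\tau^2=n^{-3\ep}k^{-2}$, unless both caps lie in one cluster with $d=1$. In that case its band has multiplicity at least four, so this cluster has $V\prec n^{3\ep-1/2}$. The cluster at the other end of the band has $V\prec n^{-1/2}/\tau$. The product is then $\prec n^{-3\ep/2}k^{-2}$.

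\emph{Step 6: proof of (b).} Let $r$ be the number of bands. At most two clusters are exceptional, so \eqref{eq:cluster} bounds the product by $n^{2/3+2\ep-\ep r+o(1)}$. This suffices if $r\geqslant1/\ep$.

Otherwise choose $m_*\in\{4(4r)^i:0\leqslant i\leqslant r\}$ such that no multiplicity lies in $(m_*,4rm_*]$. Call the bands of multiplicity above $m_*$, their ends, and the clusters containing these ends \emph{thick}. A cluster with exactly one thick vertex has more than two loops there, so (ii) applies to it. Hence in every thick cluster, $W$ times the factors $n^{-1/2}$ of its thick vertices is $\prec1$.

Each word from $\cR_{\rm ns}$ traverses a band, so at least $j_0-1$ pieces contain a link and no cap. Choose $j_0(\ep)$ so that always $j_0-1>4r^2m_*$. Then more than $m_*$ of these pieces have the same endpoints, which are therefore thick. By (ii) or (iii), the bound $\prec1$ for their cluster improves to $\prec1/L_1$. Also, each half traverses a thick band.

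If no cluster is exceptional, we are done. Exceptional clusters have degree at most four, so they are not thick. If there is one, some band joins a thick cluster to a cluster that is not thick. Its end in the thick cluster supplies an unused factor of at most $\tau$, and the product is $\prec n^{1/3+\ep/2}\tau/L_1\leqslant1/L_1$. If there are two, each half begins and ends in one of them, so such bands are traversed at least four times. They supply a factor $\tau^2$ or $n^{-1/2}$, and the product is $\prec n^{2/3+\ep}n^{-1/2}/L_1=n^{-1/6+3\ep}$.
\end{proof}

\subsection{Simple words}

Let $Z_{\rm s}=1+\sum\cL_w\otimes\uA_w$, the sum being over the nonempty words that are simple of order $t_0$ and have syllables of length at most $L_1$. By \eqref{eq:l1}, $\|Z_{\rm s}\|\prec1$.

\begin{lem}\label{lem:crowded}
W.h.p., $\|\cB_2Z_{\rm s}\cB_2\|\leqslant n^{-1/500}$.
\end{lem}

\begin{proof}
Write each word of $Z_{\rm s}\cB_2$ as $uw_0v$, where $w_0$ is its first syllable longer than $n^{1/100}$. Then $u$ has at most $n^{1/50}$ edges. For fixed $u$, $v$ and residue of $|w_0|$ modulo $p$, the length $|w_0|$ ranges over an interval of its residue class, by the definition of simple words. So if $u$ goes from $\alpha$ to $\beta$, the factor $\cL_u\otimes\uA_u$ stands between operators $\mathsf b(P_{\alpha^*})$ and $\mathsf b'(P_\beta)$. These have norm $O(\log n)$ and satisfy \eqref{eq:symbol} with $L=n^{1/100}$. Since $|1-D_\ell(e^{i\theta})|\leqslant\ell|\theta|$, multiplying them by $D_\ell$ with $\ell=\lceil n^{1/200}\rceil$ changes them by $O(n^{-1/200})$. Corollary \ref{cor:free} and \eqref{eq:l1} now give $\E\|\cB_2Z_{\rm s}\cB_2\|\prec n^{-1/400}$.
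\end{proof}

\begin{prop}\label{prop:simple}
Let $\cW$ be a set of simple words of bounded order, with syllables of length at most $L_2$. Then
\[
\E\Big\|\sV_3\sum_{w\in\cW}\cL_w\otimes\uA_w\;\sU_3\Big\|\prec n^{-\ep}k^{-1}.
\]
Empty words, for which $\uA_w=\Pi_0$, are allowed.
\end{prop}

\begin{proof}
Fix the initial and final states. Put $P=P_{\alpha^*}$, $P'=P_\beta$, $\Psi=\Psi_{L_3}$ and $\ell_0=n^{2/3-\ep}$. Let $\ell(x)$ be the length of the $P$-cycle of $x$, and let $\Sigma$ be the coordinate projection onto $\{\ell(x)\leqslant\ell_0\}$. Define $\ell'$ and $\Sigma'$ from $P'$. Taking adjoints and reversing words exchanges the roles of $P$ and $P'$, up to multiplication by permutation matrices. So it suffices to bound the operator with $1-\Sigma$ inserted on the left, and the operator with $\Sigma$ and $\Sigma'$ inserted on the two sides.

\emph{Step 1: long cycles.} The matrix $\Theta=(1-\Sigma)\Psi(P)$ has entries at most $n^{o(1)}/\ell_0$. Apply Lemma \ref{lem:second}, or the ordinary Hilbert--Schmidt norm for the empty word. Since $1/\ell_0=n^{-5\ep}k^{-2}$, it suffices to show that
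\begin{equation}\label{eq:switch}
\sum_{w,w',j}a(w)a(w')\psi_j\,|\E\Tr\uA_h\Theta|\prec1/\ell_0,\qquad h=w(P')^j(w')^{-1}.
\end{equation}
By Lemma \ref{lem:loops}, $\Tr\Psi(P)\prec n/L_3$. So the terms with $j=0$ contribute $\prec n/L_3^2\leqslant1/\ell_0$. Let $j\neq0$. For independent uniform labels $x,z$,
\[
\E\Tr\uA_h\Theta=n\,\E\big[\Theta(xh,x)-\Theta(xh,z)\big].
\]
The row $\Theta(xh,\cdot)$ is determined by exploring the $O(\log^2n)$ fans of $h$ from $x$, and then the two fans of $P^{\pm1}$ of length $pL_3$ from $xh$.

Let $\pi$ move every corner of $Y_n$ one step around its cusp in the direction of $P$. Call the step $\kappa\to\pi\kappa$ a \emph{lane}. Each edge carries two lanes, which we call opposite, and a fan runs forwards or backwards along consecutive lanes. Let $\xi_0,\zeta_0$ be the corners of $P$ at $x,z$. Put $\xi_i=\pi^i\xi_0$ and $\zeta_i=\pi^i\zeta_0$ for $|i|\leqslant\rho=\lceil\log^3n\rceil$. An index $|i|<\rho$ is \emph{clear} if the explored fans use neither the lane opposite to $\xi_i\to\xi_{i+1}$ nor the lane opposite to $\zeta_i\to\zeta_{i+1}$. Let $\mathcal A$ be the event that
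\begin{itemize}
\item[(A1)] the corners $\xi_i,\zeta_i$ lie on pairwise distinct vertices;
\item[(A2)] none of them is the first or last corner of a fan of $h$, or the corner of $P$ at $xh$;
\item[(A3)] there are clear indices $i_-<0\leqslant i_+$.
\end{itemize}
On $\mathcal A$, take $i_\pm$ closest to zero. For $i=i_\pm$, switch the two edges carrying $\xi_i\to\xi_{i+1}$ and $\zeta_i\to\zeta_{i+1}$, so that now $\xi_i\to\zeta_{i+1}$ and $\zeta_i\to\xi_{i+1}$. Let $\iota$ exchange $\xi_i$ and $\zeta_i$ for $i_-<i\leqslant i_+$. Except on the four opposite lanes, which are unused, the new rotation is $\iota\pi\iota$. By (A2), every explored fan is therefore replaced by its image under $\iota$. In particular $xh$ and $\ell(xh)$ are unchanged, while $\Theta(xh,x)$ and $\Theta(xh,z)$ are exchanged. The event $\mathcal A$ and the clear indices are preserved. So for fixed $x,z$ the switch is an involution of $\mathcal A$, and
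\[
|\E\Tr\uA_h\Theta|\prec n\,\PP(\mathcal A^c)/\ell_0 .
\]

It remains to show that the weighted sum of $\PP(\mathcal A^c)$ is $\prec1/n$. Condition (A1) fails with probability $O(\rho^2/n)$. Given (A1), reveal the two paths through the $\xi_i$ and the $\zeta_i$, and let $B$ be the set of their free sides. Each opposite lane is then a strand with one edge. If (A3) fails, the fans reach at least $\rho-1$ of these strands. By Lemma \ref{lem:incidents} this needs $\rho/5$ incidents, which has probability less than $1/n$.

Condition (A2) fails at some $\zeta_i$ with probability $\prec1/n$, as $z$ is uniform. If it fails at $\xi_i$, then $x$ is fixed by a closed path $u$ made of an initial part of $h$ and a fan with $|i|$ edges. We check that $u\neq1$. Lift $h$ to $\mathbb H$ and put the cusp of $P'$ at $\infty$. The cusp of $\xi_0$ and those of the syllables of $w$ are distinct, and they lie in the closed interval under the triangle from which $w$ crosses its last pivot (its initial edge, if $w$ is empty). The cusps of $(w')^{-1}$ and of the final corner lie in the translate of this interval by $p|j|\geqslant2$ triangles. So no corner listed in (A2) lifts to the cusp of $\xi_0$, and $u\ne1$. Corollary \ref{cor:loops} and \eqref{eq:l1} now give the required bound. This proves \eqref{eq:switch}.

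\emph{Step 2: short cycles.} By \eqref{eq:l1} it suffices to treat a single word $w$, uniformly. Let $\Pi\leqslant\Sigma$ project onto the functions that are also $P$-invariant, and define $\Pi'$ likewise. Then $\Sigma\Psi(P)\leqslant C\Pi+C(\ell_0/L_3)\Sigma$, where $\ell_0/L_3=n^{-\ep}k^{-1}$. Also $\|\Sigma\mathbf J\Sigma'\|/n\prec\ell_0/n\leqslant n^{-\ep}k^{-1}$ by Lemma \ref{lem:loops}. So we need to bound
\[
\|\Pi A_w\Pi'\|+k^{-1/2}\|\Pi A_w\Sigma'\|+k^{-1/2}\|\Sigma A_w\Pi'\| .
\]
Let $\Xi$ and $\Xi'$ be the sums of $1/\ell(x)$ and of $1/\ell'(xw)$ over the $x$ with $\ell(x),\ell'(xw)\leqslant\ell_0$. Using normalized indicators of cycles as bases, the three norms are at most $\Xi+\Xi'$, $\sqrt\Xi$ and $\sqrt{\Xi'}$. By symmetry it is enough to prove $\E\,\Xi\prec n^{-1/3}$. After a dyadic decomposition, this follows from
\begin{equation}\label{eq:two}
\PP\big(\ell(x)\leqslant L,\ \ell'(xw)\leqslant\ell_0\big)\prec\frac Ln\cdot\frac{L_2}n\qquad(1\leqslant L\leqslant\ell_0).
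\end{equation}

Explore the fan of $P$ from $x$ for $pL$ steps, with $B$ the two sides at $x$ other than its first source. If the fan closes up, the last edge it reveals is an incident. Two incidents have probability $O(L^2/n^2)$, and one has probability $O(L/n)$. If the closing step is the only incident, its target is the other side of the starting corner. The third side at $x$ is then still free, and $\nu_0\leqslant2$. The word $w$, followed by $p\ell_0$ steps of the fan of $P'$, is a reduced path leaving through that side. By Lemma \ref{lem:fresh}, its last fan returns to its first corner with conditional probability $\prec L_2/n$. This proves \eqref{eq:two}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We choose the constants in the following order. Take $j_0$ from Proposition \ref{prop:fine} and put $M_1=10^4j_0$. Take $M$ large in terms of $M_1$ and $\ep$, and $N$ large in terms of $M$. Then take $R,Q$ from Proposition \ref{prop:error}, and finally $t_0$ from Proposition \ref{prop:fine}. All bounds below hold w.h.p.

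\emph{Inverting $1-\cB_1$.} By Proposition \ref{prop:error}, $\|\cE\|\leqslant n^{-N/3}$. As $\cB_1$ is compact, \eqref{eq:parametrix} and \eqref{eq:crude} show that $Z=(1-\cB_1)^{-1}$ exists and
\[
\|Z-\cR_{\rm s}-\cR_{\rm ns}\|\leqslant n^{8-N/3}.
\]
A labelled word that is not tame has a unique critical prefix. So $Z_{\rm s}-\cR_{\rm s}$ is a sum over simple suffixes $v$ of $\cE_{\cW(v)}$ times an operator of norm $O(a(v))$, where $\cW(v)=\{u:uv\text{ is simple of order }t_0\}$. Proposition \ref{prop:error} and \eqref{eq:l1} give $\|Z_{\rm s}-\cR_{\rm s}\|\leqslant n^{-N/3}$. Thus, in products with at most $M$ factors $Z$, we may replace $Z$ by $\cR_{\rm s}+\cR_{\rm ns}$, and $\cR_{\rm s}$ by $Z_{\rm s}$, with an error $O(1/n)$.

\emph{Adding $\cB_2$.} Put $\mathcal Y=\widehat\cB_2\sV_1Z\sU_1$. By Lemma \ref{lem:factor}, $\|\mathcal Y\|\leqslant n^8$ and
\[
\mathcal Y^{M_1}=\widehat\cB_2\sV_1Z(\cB_2Z)^{M_1-1}\sU_1 .
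\]
Expand this into monomials. Those with at least $j_0$ factors $\cR_{\rm ns}$ contribute at most $n^{-\ep/3}$, by Proposition \ref{prop:fine}(b). Any other monomial contains at least $M_1/2-j_0-1$ disjoint factors $\cB_2\cR_{\rm s}\cB_2$. By Lemma \ref{lem:crowded} and \eqref{eq:crude}, its norm is at most $n^{8j_0-(M_1/2-j_0-1)/500}\leqslant1/n$. Hence $\|\mathcal Y^{M_1}\|\leqslant n^{-\ep/4}$.

Since $Z(\cB_2Z)^{i+1}=Z\sU_1\mathcal Y^i\widehat\cB_2\sV_1Z$, the series
\[
Z'=\sum_{i\geqslant0}Z(\cB_2Z)^i=(1-\cB_1-\cB_2)^{-1}
\]
converges. For large $M$, its terms with $i\geqslant M$ have total norm at most $1/n$.

\emph{Adding $\cB_3$.} Expand the first $M$ terms of $Z'$ into monomials. Proposition \ref{prop:fine}(a) applies to those containing $\cR_{\rm ns}$. In the others, replace $\cR_{\rm s}$ by $Z_{\rm s}$. They become sums over simple words of bounded order, and Proposition \ref{prop:simple} applies. Therefore
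\[
\|\sV_3Z'\Pi_0\sU_3\|\leqslant n^{-\ep/3}k^{-1}.
\]
Suppose that $\cB g=g$ for some $s\in[\frac12+\delta,1]$. Then $g=Z'\cB_3g=Z'\Pi_0\cB_3g$, so
\[
\sV_3g=(\sV_3Z'\Pi_0\sU_3)\,\widehat\cB_3\,\sV_3g .
\]
Since $\|\widehat\cB_3\|\leqslant Ck$, this forces $g=0$. By Lemma \ref{lem:transfer}, w.h.p.\ $X_n$ has no new eigenvalue in $[0,\frac14-\delta^2]$. As $\delta^2=n^{-2/3+6\ep}\log^4n$ and $\ep$ is arbitrarily small, the theorem follows. \qed

\end{document}
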